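# Hermitian hemisystems and the classification of distance-regular graphs of negative type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dual polar space $\mathsf{DH}(2d-1,q^2)$ has no nontrivial $m$-ovoid when $d\ge3$, which solves a problem of Vanhove. We deduce that every distance-regular graph with classical parameters of negative type and diameter at least 4 is a Hermitian dual polar graph or a Hermitian forms graph. This completes Weng's 1999 classification.

## 1. Introduction

The points of $\mathsf{DH}(2d-1,q^2)$ are the *generators* (totally isotropic $d$-spaces) of a nondegenerate Hermitian form on $\mathbb F_{q^2}^{2d}$. A line consists of the $q+1$ generators through a totally isotropic $(d-1)$-space. An *$m$-ovoid* is a set meeting every line in $m$ points. It is *nontrivial* if $0<m<q+1$, and a *hemisystem* if $m=(q+1)/2$.

A distance-regular graph of diameter $D$ has *classical parameters* $(D,b,\alpha,\beta)$ if
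$$c_i=[i](1+\alpha[i-1]),\qquad b_i=([D]-[i])(\beta-\alpha[i]),\qquad [i]=1+b+\dots+b^{i-1}.$$
It has *negative type* if $b<-1$.

### Previous results

Every nontrivial $m$-ovoid of $\mathsf{DH}(2d-1,q^2)$, $d\ge2$, is a hemisystem (Segre [Se], Vanhove [V1]). Bamberg, Lansdown and Lee [BLL] proved the same for $\mathsf{DQ}(2d,q)$ and $\mathsf{DW}(2d-1,q)$ with $d\ge3$. For all odd $q$, hemisystems exist in $\mathsf{DH}(3,q^2)$ [CP] and in $\mathsf{DQ}(2d,q)$ [LN].

Vanhove [V2, Appendix B, Problem 7] asked whether they exist in Hermitian spaces of higher rank. The computations in [BLL] exclude $q=3,5$. His question was motivated by the following theorem.

**Weng's theorem [W2].** *A distance-regular graph of negative type with $D\ge4$, $a_1\neq0$ and $c_2>1$ is a Hermitian dual polar graph, or a Hermitian forms graph, or has classical parameters*
$$\Big(D,\ -q,\ -\frac{q+1}2,\ -\frac{1+(-q)^D}2\Big),\qquad q\text{ an odd prime power}.\tag{1}$$

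A hemisystem of $\mathsf{DH}(2D-1,q^2)$ would induce a graph with parameters (1) [V1]. Adriaensen, De Beule, D'haeseleer and Mattheus [ADDM] observed that a result claimed by Tian et al. would exclude (1) for $q\ge5$. However, they report an error that is crucial to the proof of that result, and they state that their conclusions should be regarded as unproved. They list $q=3$ as a separate open problem.

### New results

**Theorem A.** *For every prime power $q$ and every $d\ge3$, the space $\mathsf{DH}(2d-1,q^2)$ has no nontrivial $m$-ovoid.*

**Theorem B.** *Let $\Gamma$ be a distance-regular graph with classical parameters $(D,b,\alpha,\beta)$, where $b<-1$ and $D\ge4$. Then $q=-b$ is a prime power, and $\Gamma$ is either the collinearity graph of $\mathsf{DH}(2D-1,q^2)$ or the Hermitian forms graph on $D\times D$ matrices over $\mathbb F_{q^2}$.*

Theorem B has no hypothesis on $a_1$ or $c_2$. We do not classify the graphs of diameter 3. We also leave open the stronger conjecture of [BLL] that $\mathsf{DW}(5,q)$ has no hemisystem.

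Here is the idea of Theorem A. A hemisystem of $\mathsf{DH}(5,q^2)$ is a $\pm1$-valued function $f$ with zero line sums. Modulo the characteristic $p$, we split it as $f=h+h'$, where $h$ and $h'$ are combinations of traces of Frobenius on two dual families of vector bundles on a Grassmannian. A fixed point formula shows that $h^2$, $h'^2$, $h^3f$ and $h'^3f$ all have sum zero. This is incompatible with $f^2=1$.

For Theorem B we prove a converse to Vanhove's construction in diameter 4.

## 2. Trace functions

In Sections 2–4, $q=p^e$ and $k=\overline{\mathbb F}_p$. We use multi-index notation, with $\mathbf 1=(1,\dots,1)$. We write $|c|$ for the sum of the entries of $c$.

### 2.1 Generators as fixed points

Let $V=k^3\oplus k^3$ have coordinates $(x,\eta)$, and let $V^*$ have the dual coordinates $(\xi,y)$. Put $X=\mathrm{Gr}(3,V)$. For $S\in X$, let $S^\perp\subset V^*$ be its annihilator. The *standard chart* of $X$ consists of the spaces
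$$S_Z=\{(x,Zx)\},\qquad S_Z^\perp=\{(-Z^{\mathsf T}y,y)\},$$
where $Z$ is a $3\times3$ matrix. We use $x$ as coordinates on $S_Z$ and $y$ as coordinates on $S_Z^\perp$. Every basis of $V$ gives a chart of the same form.

Let $\sigma:X\to X$ raise coordinates to the $p$th power. Define
$$\theta:V^*\to V,\quad \theta(\xi,y)=(y,-\xi),\qquad \iota(S)=\theta(S^\perp),\qquad \Phi=\iota\sigma^e.$$
The fixed points of $\Phi$ are the generators of the skew-Hermitian form $x\cdot\bar\eta'-\eta\cdot\bar x'$ on $\mathbb F_{q^2}^6$. So the fixed set $\Omega$ is the point set of $\mathsf{DH}(5,q^2)$, and
$$|\Omega|=(q+1)(q^3+1)(q^5+1)\equiv1\pmod p.\tag{2}$$
We have $S_Z\in\Omega$ exactly when $Z$ is a Hermitian matrix over $\mathbb F_{q^2}$.

A *line of $X$* is a set $\{S:S_2\subset S\subset S_4\}\cong\mathbb P^1$, where $\dim S_i=i$. Each line of $\mathsf{DH}(5,q^2)$ is $Y\cap\Omega$ for a $\Phi$-stable line $Y$ of $X$.

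Let $\mathcal S$ and $\mathcal S^\perp$ be the tautological bundles, and let $L=\det\mathcal S^*$. The canonical bundle is $K_X\cong L^{-6}$. Identify $L$ with $\det(\mathcal S^\perp)^*$ so that the volume forms $dx$ and $dy$ agree on the standard chart. Put
$$W_n=\begin{cases}\mathrm{Sym}^n(\mathcal S^*)\otimes L&(n\ge0),\\ \mathrm{Sym}^{-n}((\mathcal S^\perp)^*)\otimes L&(n\le0).\end{cases}$$
On a chart, sections of $W_n$ are forms of degree $|n|$ in $x$ or in $y$, with coefficients in $k[Z]$.

The map $\theta$ restricts to isomorphisms $S^\perp\to\iota(S)$ and $\iota(S)^\perp\to S$. These give $\iota^*W_n\cong W_{-n}$, which on the standard chart exchanges $x$ and $y$.

### 2.2 Elementary maps

For a list of variables $u$, let $C_u$ be the linear operator sending $u^{pc+(p-1)\mathbf 1}$ to $u^c$ and all other monomials in $u$ to $0$. Other variables are treated as scalars. It kills partial derivatives with respect to $u$, and $C_u(u_i^pg)=u_iC_u(g)$.

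On forms of top degree, $C_u$ is the Cartier operator $C$, which is independent of coordinates [BK, §1.3]. In particular, $C$ takes polynomial top forms on $S$ to polynomial top forms on $\sigma(S)$, and it varies algebraically with $S$.

Let $n'\ge0$, and let $G$ be a homogeneous polynomial on $V$ of degree $3(p-1)+pn'-n$. Define a bundle map $T:W_n\to\sigma^*W_{n'}$ by
$$T(u\otimes\omega)=\begin{cases}C(u\,G|_S\,\omega)&\text{if }n\ge0,\ u\in\mathrm{Sym}^nS^*,\\ C((\partial_uG)|_S\,\omega)&\text{if }n\le0,\ u\in\mathrm{Sym}^{-n}(V/S).\end{cases}$$
Here $\omega\in\det S^*$, and we use $(S^\perp)^*=V/S$. The operator $\partial_u$ is the constant-coefficient differential operator given by a lift of $u$ to $\mathrm{Sym}\,V$. The choice of lift does not matter, because $C$ kills derivatives along $S$.

We call $T$ an *elementary map of sign $+$*. Exchanging $(V,S)$ with $(V^*,S^\perp)$ defines elementary maps of sign $-$, for $n'\le0$. We refer to this exchange as *duality*.

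Take the chart of any basis for the source, and the chart of its Frobenius conjugate for the target. After absorbing a constant into $G$, the maps of sign $+$ and $-$ are respectively
$$\begin{aligned}T(u(x)v(y))&=C_x\big(u(x)\,(v(\partial_\eta)G)(x,Zx)\big),\\ T(u(x)v(y))&=C_y\big(v(y)\,(u(\partial_\xi)G)(-Z^{\mathsf T}y,y)\big).\end{aligned}\tag{3}$$
We use these formulas to extend $T$ to a $k[Z]$-linear operator on all of $k[Z,x,y]$. Write $\varepsilon$ for its sign and $\partial_{ij}=\partial/\partial Z_{ij}$. The chain rule gives
$$\partial_{ij}T(g)=T(\partial_{ij}g+\varepsilon\, y_ix_j\,g).\tag{4}$$
We also have
$$T(x_i^pg)=x_iT(g)\qquad\text{if }\varepsilon=+.\tag{5}$$

**Definition.** Choose $n_0,\dots,n_e\in\{-2,\dots,2\}$ with $n_e=-n_0$, and elementary maps $T_t:W_{n_t}\to\sigma^*W_{n_{t+1}}$ for $0\le t<e$. Their successive pullbacks compose to a map
$$\tau:W_{n_0}\to(\sigma^e)^*W_{-n_0}\cong\Phi^*W_{n_0}.$$
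The function $F:\Omega\to k$, $F(S)=\operatorname{tr}\tau_S$, is a *trace function*. We call it *positive* if $n_0\ge0$ and *negative* if $n_0\le0$.

### 2.3 The fixed point formula

Let $F_1,\dots,F_r$ be trace functions, with data $n_t^\nu$ and $T_t^\nu$ for $1\le\nu\le r$. Let $Y$ be $X$ or a $\Phi$-stable line. Put
$$Y_t=\sigma^t(Y),\qquad E_t=\bigotimes_\nu W_{n_t^\nu},\qquad U_t=H^0(Y_t,K_{Y_t}\otimes E_t).$$
Let $\Theta_t:U_t\to U_{t+1}$ be $\bigotimes_\nu T^\nu_t$ followed by the Cartier operator of $Y_t$. On a chart of $X$, this is $\Theta_t=C_Z\circ\bigotimes_\nu T_t^\nu$, where the $\nu$th factor acts on its own variables $x^\nu,y^\nu$.

**Lemma 2.1.** *Suppose that $H^i(Y,K_Y\otimes E_0)=0$ for all $i>0$, and that some $\Theta_t$ is zero. Then $\sum_{Y\cap\Omega}F_1\cdots F_r=0$.*

*Proof.* The transposes of the maps $\tau$ give a map $\Phi^*E_0^*\to E_0^*$, and hence an endomorphism of each $H^i(Y,E_0^*)$. Since $d\Phi=0$, the Woods Hole formula [SGA5, III, 6.12; Ta, Appendix A] says that the alternating sum of their traces equals $\sum_{Y\cap\Omega}F_1\cdots F_r$.

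By Serre duality, only $i=\dim Y$ contributes. The Cartier operator is Serre dual to Frobenius pullback [BK, §1.3]. So the transpose of the remaining endomorphism is, up to sign, $\Theta_{e-1}\cdots\Theta_0$ followed by the isomorphism $U_e\cong U_0$ induced by $\iota$. This is zero. ∎

## 3. Three vanishing results

**Proposition 3.1.** *A trace function has sum zero on every line of $\mathsf{DH}(5,q^2)$.*

*Proof.* We apply Lemma 2.1 with $r=1$ and $Y$ a line. On a line, both $\mathcal S^*$ and $(\mathcal S^\perp)^*$ are isomorphic to $\mathcal O(1)\oplus\mathcal O^2$, and $K_Y\otimes L\cong\mathcal O(-1)$. Hence $H^1(Y,K_Y\otimes E_0)=0$.

If some $n_t=0$, then $U_t=0$ and we are done. Otherwise the sequence $(n_t)$ changes sign. By duality, it suffices to show that $\Theta_t=0$ when $n_t<0<n_{t+1}$.

Choose a chart in which $Y_t$ is the closure of $\{Z=\mathrm{diag}(z,0,0)\}$. The summand $\mathcal O(1)$ of $(\mathcal S^\perp)^*$ corresponds to $y_1$. So $U_t$ is spanned by elements $s=z^ay_1^m\,u(y_2,y_3)$ with $a<m\le2$.

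By (4), $\Theta_t(x_1y_1g)=-\Theta_t(\partial_zg)$ for every polynomial $g$. The polynomial $x_1^{2p}s$ is divisible by $(x_1y_1)^m$ and has degree less than $m$ in $z$. Using (5), we get $x_1^2\Theta_t(s)=\Theta_t(x_1^{2p}s)=0$. ∎

We next need some standard facts, all valid in every characteristic [J, II.4–5]. On the variety of full flags $S_1\subset\dots\subset S_6=V$, put $\mathcal L(\mu)=\bigotimes_i(S_i/S_{i-1})^{-\mu_i}$.

* A tensor product of symmetric powers of $\mathcal S^*$ has a filtration by the bundles $\nabla(\lambda)$ associated with dual Weyl modules of $\mathrm{GL}_3$. The partitions $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ that occur are given by Pieri's rule.
* The bundle $\nabla(\lambda)\otimes L^{-r}\otimes\mathrm{Sym}^m(V/\mathcal S)$ has the same cohomology as $\mathcal L(\lambda_1-r,\lambda_2-r,\lambda_3-r,0,0,-m)$.
* If $\mu$ is nonincreasing, then $\mathcal L(\mu)$ has no higher cohomology (Kempf's theorem).
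* A line bundle whose degree on the fibres of a $\mathbb P^r$-bundle lies in $[-r,-1]$ has no cohomology.

**Proposition 3.2.** *If $F_1,F_2$ are both positive or both negative, then $\sum_\Omega F_1F_2=0$.*

*Proof.* We show that $K_X\otimes E_0$ has no cohomology. By duality, assume $n_0^1,n_0^2\ge0$. It suffices to consider
$$\mathcal L(\lambda_1-4,\lambda_2-4,-4,0,0,0),\qquad 0\le\lambda_2\le2,$$
which we may regard as a bundle on the variety of flags $S_1\subset S_2\subset S_3$.

Forgetting $S_3$ is a $\mathbb P^3$-bundle on whose fibres the degree is $-4$. The only nonzero direct image is the third. It equals
$$\mathcal L(\lambda_1-4,\lambda_2-4,0,0,0,0)\otimes\det(V/S_2)\cong\mathcal L(\lambda_1-3,\lambda_2-3,0,0,0,0).$$
Forgetting $S_2$ is now a $\mathbb P^4$-bundle on whose fibres the degree is $\lambda_2-3\in[-3,-1]$. So all cohomology vanishes. ∎

**Proposition 3.3.** *If $F_1,F_2,F_3$ are all positive or all negative, and $F_4$ is any trace function, then $\sum_\Omega F_1F_2F_3F_4=0$.*

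*Proof.* We verify the hypotheses of Lemma 2.1 for $Y=X$. Each $K_X\otimes E_t$ is the tensor product of $L^{-2}$ with four symmetric powers.

*Step 1: higher cohomology.* By duality, assume $n_0^1,n_0^2,n_0^3\ge0$. It suffices to consider
$$\mathcal L(\lambda_1-2,\lambda_2-2,\lambda_3-2,0,0,-m),\qquad m\ge0.$$
If $\lambda_3\ge2$, apply Kempf's theorem. Otherwise, regard the bundle as living on flags with $S_4$ omitted. Forgetting $S_3$ is then a $\mathbb P^2$-bundle with fibre degree $\lambda_3-2\in\{-1,-2\}$, so there is no cohomology.

*Step 2: two properties of sections.* Write $s\in U_t$ on the standard chart as a polynomial $s(Z,x,y)$. It involves $x^\nu$ only if $n_t^\nu>0$, and $y^\nu$ only if $n_t^\nu<0$.

First, we claim that
$$\deg_Zs\le2.\tag{6}$$
The opposite chart has coordinates $Z^{-1}$, $\eta=Zx$ and $\xi=-Z^{\mathsf T}y$, and $d\eta=\det(Z)\,dx$. Regularity on that chart gives
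$$\det(Z)^2s=s'(Z^{-1},Zx,-Z^{\mathsf T}y),$$
where $s'$ is a polynomial of degree $\sum_\nu|n^\nu_t|\le8$ in its last two arguments. Replacing $Z$ by $cZ$ and comparing degrees in $c$ proves (6).

Second, for all nonzero $u,v\in k^3$ and every fixed $Z$, we claim that
$$s\in\big(v\cdot x^\nu,\ u\cdot y^\nu:\ 1\le\nu\le4\big)^2.\tag{7}$$
Indeed, restrict $s$ to the line of $X$ containing the points $Z+c\,uv^{\mathsf T}$, $c\in k$. The summands $\mathcal O(1)$ of $\mathcal S^*$ and $(\mathcal S^\perp)^*$ correspond to $v\cdot x$ and $u\cdot y$. The part of $s$ of degree $i$ in these variables is a section of a sum of copies of $\mathcal O(i-2)$. It vanishes for $i<2$.

*Step 3: a change of sign.* Suppose that at most two of the $n_t^\nu$ are $>0$ and at most two are $<0$. At any point $(Z,x,y)$, we can choose $v$ orthogonal to all the $x^\nu$ occurring in $s$, and $u$ orthogonal to all the $y^\nu$ occurring in $s$. Then (7) gives $U_t=0$, and we are done.

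So we may assume that, for each $t$, at least three of the $n_t^\nu$ are nonzero and have the same sign. Since $n_e^\nu=-n_0^\nu$, this sign changes at some step. By duality and relabelling, it suffices to prove that $\Theta_t=0$ when at least three of the $n_t^\nu$ are $<0$ and $n_{t+1}^1,n_{t+1}^2,n_{t+1}^3>0$.

*Step 4: vanishing at the change of sign.* Let $s\in U_t$. It involves at most one $x^\nu$. Fix $Z$ and $x$, and choose $v$ orthogonal to that vector. By (7), the resulting polynomial in $y$ lies in $I_u^2$ for every $u\ne0$, where
$$I_u=(u\cdot y^1,\dots,u\cdot y^4).$$
For independent $u,u'$ we have $I_u^2\cap I_{u'}^2=I_u^2I_{u'}^2$, since the two ideals are generated by disjoint sets of coordinates. Hence, as a polynomial in $y$,
$$s\text{ vanishes to order at least 4 wherever }\dim\langle y^1,\dots,y^4\rangle\le1.\tag{8}$$

Let $\varepsilon_\nu$ be the sign of $T_t^\nu$, so that $\varepsilon_1=\varepsilon_2=\varepsilon_3=+$. Put
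$$A_{ij}=\sum_{\nu=1}^4\varepsilon_\nu\,y_i^\nu x_j^\nu,\qquad \Delta=\det(x^1,x^2,x^3).$$
By (4) and (5), every polynomial $g$ satisfies
$$\Theta_t(A_{ij}g)=-\Theta_t(\partial_{ij}g),\qquad \Theta_t(\Delta^pg)=\Delta\,\Theta_t(g).\tag{9}$$

After inverting $\Delta$, the nine $A_{ij}$ together with the three entries of $y^4$ form a system of linear coordinates in place of $y^1,\dots,y^4$. Where all $A_{ij}$ vanish, the vectors $y^1,y^2,y^3$ are multiples of $y^4$. So by (8), the coefficient in $s$ of each monomial in $Z$ lies in $(A_{ij})^4\,k[x,y,\Delta^{-1}]$.

For large $N$, it follows from this and (6) that $\Delta^{pN}s$ is a sum of terms
$$A_{i_1j_1}A_{i_2j_2}A_{i_3j_3}A_{i_4j_4}\,g,\qquad \deg_Zg\le2.$$
The $A_{ij}$ do not involve $Z$, so three applications of the first identity in (9) show that $\Theta_t$ kills each term. The second identity then gives $\Delta^N\Theta_t(s)=0$. Thus $\Theta_t(s)=0$. ∎

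This is where rank 2 behaves differently. The canonical bundle of $\mathrm{Gr}(2,4)$ is $L^{-4}$, so the factor $L^{-2}$ is absent.

## 4. Proof of Theorem A

The next proof uses Stickelberger's congruence and base-$p$ carries, in the spirit of Chandler, Sin and Xiang [CSX].

**Proposition 4.1.** *If $f:\Omega\to\mathbb Z$ has sum zero on every line, then $f\bmod p$ is a $k$-linear combination of trace functions.*

*Proof.* Work in $\overline{\mathbb Q}_p$, whose ring of integers has maximal ideal $\mathfrak m$ and residue field $k$. Fix a primitive $p$th root of unity $\zeta$. Put $\pi=\zeta-1$ and $\psi(z)=\zeta^{\mathrm{Tr}_{\mathbb F_q/\mathbb F_p}z}$. For a Hermitian matrix $H$, write $f(H)=f(S_H)$.

*Step 1: Fourier support.* Expand
$$f(H)=\sum_R\hat f(R)\,\psi(\operatorname{tr}HR),$$
where $R$ runs over the Hermitian matrices. Let $0\ne u\in\mathbb F_{q^2}^3$, and write $u^*$ for its conjugate transpose. The matrices $H+c\,uu^*$, $c\in\mathbb F_q$, are $q$ points of a line. Its remaining point is
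$$\{(x,Hx):u^*x=0\}+\langle(0,u)\rangle.$$
This point is unchanged when $uz^*+zu^*$ is added to $H$. Since line sums vanish, the function
$$\sum_cf(H+c\,uu^*)=q\sum_{u^*Ru=0}\hat f(R)\,\psi(\operatorname{tr}HR)$$
is invariant under these translations.

Consequently, if $\hat f(R)\neq0$ and $u^*Ru=0$, then $Ru=0$. A nondegenerate Hermitian space of dimension at least 2 over a finite field has a nonzero isotropic vector. So $R$ has rank at most 1, and we can write
$$f(H)=\sum_{w\in\mathbb F_{q^2}^3}\varphi(w)\,\psi(w^*Hw)\tag{10}$$
for some $\overline{\mathbb Q}_p$-valued function $\varphi$.

*Step 2: reduction modulo $\mathfrak m$.* Let $\tilde z$ be the Teichmüller lift of $z$, with the convention $0^0=1$. Stickelberger's congruence [La, Chapter 1] says that on $\mathbb F_{p^r}$,
$$\zeta^{\mathrm{Tr}\,z}=\sum_{n=0}^{p^r-1}\gamma_n\tilde z^{\,n},\qquad \frac{\gamma_n}{\pi^{\sum_t m_t}}\equiv\frac1{\prod_t m_t!}\pmod{\mathfrak m},$$
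where the $m_t$ are the base-$p$ digits of $n$.

Let $M=(M_0,\dots,M_{e-1})$ run over tuples of $3\times3$ matrices with entries in $\{0,\dots,p-1\}$. Write $|M|$ for the sum of all the entries, and $M!$ for the product of their factorials. Since $H_{ji}=H_{ij}^q$, the functions
$$H^M=\prod_{t,i,j}\tilde H_{ij}^{\,p^tM_t(i,j)}$$
are the lifts of the reduced monomials in $H_{ii}\in\mathbb F_q$ and $H_{ij}\in\mathbb F_{q^2}$, $i<j$. So they form a basis, over the ring of integers, for the integral-valued functions of $H$.

For $0\le t<e$, let $d_t\in\mathbb N^3$ be the vector of column sums of $M_t$, and let $d_{t+e}$ be its vector of row sums. Put $r(M)=\sum_{t=0}^{2e-1}p^td_t$. The *class* of $M$ is the unique $a\in\{0,\dots,q^2-1\}^3$ such that $w^{r(M)}=w^a$ as functions on $\mathbb F_{q^2}^3$.

Apply Stickelberger's congruence to each term of
$$w^*Hw=\sum_i\bar w_iH_{ii}w_i+\sum_{i<j}\mathrm{Tr}_{\mathbb F_{q^2}/\mathbb F_q}(\bar w_iH_{ij}w_j).$$
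For $M$ of class $a$, the coefficient of $H^M$ in (10) is then
$$\gamma_M\sum_w\varphi(w)\tilde w^a,\qquad\text{where }\ \gamma_M/\pi^{|M|}\equiv1/M!\pmod{\mathfrak m}.$$
All these coefficients are integral, and the sum over $w$ depends only on $a$. So only those $M$ that minimise $|M|$ in their class survive modulo $\mathfrak m$. Hence $f(H)\bmod p$ is a linear combination of the reductions of
$$P_a(H)=\sum_{M\text{ minimal in class }a}\frac{H^M}{M!}.$$

*Step 3: the minimal tuples.* Fix a nonempty class $a$. Let $a_t\in\{0,\dots,p-1\}^3$ be its digit vectors, indexed by $t\in\mathbb Z/2e$.

For $M$ in this class, put $c_0=(r(M)-a)/(q^2-1)\in\mathbb N^3$. Carrying out the addition $r(M)+c_0=a+q^2c_0$ in base $p$ gives unique carries $c_t\in\mathbb N^3$ such that
$$d_t+c_t=a_t+p\,c_{t+1}\qquad(t\in\mathbb Z/2e).\tag{11}$$
Set $n_t=|c_t|-|c_{t+e}|$. Since $|d_t|=|d_{t+e}|$, we have
$$n_{t+e}=-n_t,\qquad n_t=p\,n_{t+1}+|a_t|-|a_{t+e}|.\tag{12}$$
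Iterating gives
$$(q^2-1)n_t=|a^{(t+e)}|-|a^{(t)}|,\qquad a^{(t)}=\sum_{s=0}^{2e-1}p^sa_{t+s}.$$
So $n_t$ depends only on $a$. Two cyclic rotations of a string of $2e$ digits differ by less than $q^2-1$. Hence $|n_t|\le2$.

Summing (11) gives
$$2|M|=\sum_t|a_t|+(p-1)\sum_t|c_t|.$$
Moreover $|c_t|\ge n_t^+:=\max(n_t,0)$. Call a solution $(M,c)$ of (11) *tight* if $|c_t|=n_t^+$ for every $t$.

Every tight solution has class $a$. Indeed, (11) gives $r(M)=a+(q^2-1)c_0$, so we need only consider a coordinate in which $a$ is zero. In that coordinate $c_t\le pc_{t+1}$ for all $t$. Since some $c_s=0$, all the carries vanish in that coordinate, and so does $r(M)$.

A tight solution exists. By (12), $n_t^+\le pn_{t+1}^++|a_t|$. Start with $c_s=0$ at an index where $n_s^+=0$, and go backwards around the cycle, choosing
$$0\le c_t\le a_t+pc_{t+1},\qquad |c_t|=n_t^+.$$
The process returns to $c_s=0$. Define $d_t\ge0$ by (11). Then $|d_t|=|d_{t+e}|$ by (12), so there is a nonnegative integer matrix $M_t$ with these column and row sums. One of $c_{t+1},c_{t+e+1}$ is zero. So one of $d_t,d_{t+e}$ has all entries at most $p-1$, and hence so does $M_t$.

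Therefore the minimal tuples of class $a$ are exactly the tight solutions of (11).

*Step 4: $P_a$ is a trace.* For $0\le t<e$, define $T_t:W_{n_t}\to\sigma^*W_{n_{t+1}}$ using
$$G=\frac{x^{(p-1)\mathbf 1-a_t}\,\eta^{a_{t+e}}}{a_{t+e}!}\quad\text{if }n_{t+1}\ge0,\qquad G=\frac{y^{(p-1)\mathbf 1-a_{t+e}}\,\xi^{a_t}}{a_t!}\quad\text{if }n_{t+1}<0.$$
These have the required degrees by (12).

The monomials $x^{c_t}y^{c_{t+e}}$ with $|c_t|=n_t^+$ and $|c_{t+e}|=n_{t+e}^+$ form a basis of $W_{n_t}$ on the standard chart. Formula (3) and the multinomial theorem give
$$T_t(x^{c_t}y^{c_{t+e}})=\pm\sum\frac{Z^{M_t}}{M_t!}\,x^{c_{t+1}}y^{c_{t+e+1}}.$$
The sum is over the basis monomials of $W_{n_{t+1}}$ and the matrices $M_t$ satisfying (11) at $t$ and $t+e$. The sign depends only on $a$ and $t$.

At $S_H$, the map $T_t$ is evaluated at $Z=(H_{ij}^{p^t})$, and the final identification exchanges $x$ and $y$. So the trace is a sum over the tight solutions of (11), and it equals $\pm P_a(H)\bmod\mathfrak m$.

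*Step 5: extension to $\Omega$.* We have found a combination of trace functions that agrees with $f\bmod p$ on the standard chart. This chart consists of the generators at distance 3 from $S_\infty=\{(0,\eta)\}$. By Proposition 3.1, the difference of the two functions has zero line sums.

A point at distance $i<3$ from $S_\infty$ lies on a line whose other points are all at distance $i+1$. By downward induction on $i$, the difference vanishes everywhere. ∎

**Proof of Theorem A.** A nontrivial $m$-ovoid is a hemisystem [V1, Theorem 3]. Restricting to the generators through a totally isotropic $(d-3)$-space, we may assume $d=3$.

Let $f$ be $1$ on the hemisystem and $-1$ elsewhere. By Proposition 4.1, we can write $f=h+h'$ over $k$, where $h$ is a combination of positive trace functions and $h'$ is a combination of negative ones. Expanding shows that
$$f^4=3f^2(h^2+h'^2)-2f(h^3+h'^3).$$
Sum this over $\Omega$ and use $f^2=1$. By Propositions 3.2 and 3.3,
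$$|\Omega|=3\sum_\Omega(h^2+h'^2)-2\sum_\Omega(h^3f+h'^3f)=0\quad\text{in }k.$$
This contradicts (2). ∎

## 5. From graphs to hemisystems

From now on $a_i,b_i,c_i$ denote intersection numbers, and $\partial$ denotes graph distance.

An induced subgraph is *strongly closed* if, whenever it contains $x$ and $y$, it contains every $z$ with $\partial(x,z)+\partial(z,y)\le\partial(x,y)+1$. An *$i$-flat* is a regular strongly closed subgraph of diameter $i$. A graph of diameter $D$ is *$D$-bounded* if any two vertices $x,y$ lie in a $\partial(x,y)$-flat. A *parallelogram of length $i\ge2$* is a quadruple $x,y,z,w$ with
$$\partial(x,y)=\partial(z,w)=1,\qquad\partial(x,w)=i,\qquad\partial(x,z)=\partial(y,z)=\partial(y,w)=i-1.$$

We use the following published results about a distance-regular graph $\Gamma$ of diameter $D\ge4$.

* **(F1)** If $\Gamma$ has negative type, it has no parallelograms [LW]. In particular, it has no induced $K_{1,1,2}$.
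* **(F2)** If $\Gamma$ has no parallelograms, $a_2\ne0$ and $b_1>b_2$, then it is $D$-bounded. See [HPW], which completes work of Hiraki, Suzuki and Weng.
* **(F3)** If $\Gamma$ is $D$-bounded, then nonempty intersections of flats are flats, and two vertices at distance $i$ lie in a unique $i$-flat. Each $i$-flat is distance-regular, with the same $a_j$ and $c_j$ as $\Gamma$ for $j\le i$ [W1, W2].
* **(F4)** If $\Gamma$ is $D$-bounded and has negative type, then $\beta=\alpha(1+b^D)/(1-b)$ [W1].
* **(F5)** If $\Gamma$ is the collinearity graph of a thick regular near $2D$-gon and is $Q$-polynomial, then it is a Hamming graph or a dual polar graph [DV].
* **(F6)** If $\Gamma$ has classical parameters $(D,-2,-3,-1-(-2)^D)$, then it is the Hermitian forms graph over $\mathbb F_4$ [IS].

Write $\langle i\rangle=(q^{2i}-1)/(q^2-1)$.

**Proposition 5.1.** *If a graph with parameters (1) exists for some $D\ge4$, then $\mathsf{DH}(7,q^2)$ has a hemisystem.*

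*Proof.* With $b=-q$, the parameters give
$$c_i=\frac{(1-b^i)(1+b^{i-1})}{2(q+1)},\qquad a_i+c_i=\frac{q-1}2\langle i\rangle.\tag{13}$$
By (F1) and (F2), the graph is $D$-bounded. The numbers (13) do not depend on $D$. Passing to a 4-flat, we may therefore assume $D=4$. Call the 1-, 2- and 3-flats *lines*, *quads* and *hexes*.

*Step 1: the local geometry.* By (F3), the $i$-flat through two vertices at distance $i$ lies in every flat containing both.

Let $F$ be an $i$-flat, let $x\in F$, and let $z\notin F$ be adjacent to $x$. Choose $y\in F$ with $\partial(x,y)=i$. Strong closure gives $\partial(y,z)=i+1$. The $(i+1)$-flat through $y$ and $z$ contains $x$, so it is the smallest flat containing $F$ and $z$.

By (13), an $i$-flat through $x$ contains $\langle i\rangle$ lines through $x$. Thus the lines and quads through $x$ form a linear space of dimension 3 whose planes are projective planes of order $q^2$. So the flats through $x$ form $\mathrm{PG}(3,q^2)$. In particular:

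* an $i$-flat with $i\le3$ lies in $\langle4-i\rangle$ hexes, and is their intersection;
* two distinct hexes that meet intersect in a quad;
* a hex that meets a quad contains it or meets it in a line.

*Step 2: an eigenvalue computation.* In diameter $D$, (13) and the recurrence $k_{i+1}=k_ib_i/c_{i+1}$ give the valencies
$$k_i=\tfrac12(1+b^{-i})\,q^{i^2}{D\brack i}_{q^2}.$$
The Gaussian binomial theorem then gives
$$s_r:=\sum_ik_ib^{-ri}=\tfrac12\big(P(b^{-r})+P(b^{-r-1})\big),\qquad P(z)=\prod_{j=1}^D(1+q^{2j-1}z).$$
Taking $r=0$ shows that an $i$-flat, $i\ge1$, has $v_i=\frac12\prod_{j=1}^i(1+q^{2j-1})$ vertices. For $D=4$, the polynomial $P$ vanishes at $b^{-1}$, $b^{-3}$ and $b^{-5}$. Hence $s_1=s_2$ and $s_3=s_4$.

Put $n=v_4$. Let $B_r$ be the matrix with entries $b^{-r\partial(x,y)}$, and let $J$ be the all-ones matrix. By [BCN, Corollary 8.4.2], there is a $Q$-polynomial ordering $E_0,E_1,\dots$ of the primitive idempotents in which $E_1$ is a multiple of $B_1-(s_1/n)J$. Since $B_2$ is the entrywise square of $B_1$,
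$$B:=B_2-(s_2/n)J=\rho E_1+\rho'E_2$$
for some $\rho,\rho'$. Taking traces gives
$$\operatorname{tr}B=n-s_2,\qquad \operatorname{tr}B^2=ns_4-s_2^2,\qquad \rho=\frac{\operatorname{tr}BE_1}{\operatorname{tr}E_1}=\frac{ns_3-s_1s_2}{n-s_1}.$$
So $\operatorname{tr}B^2=\rho\operatorname{tr}B$, which forces $\rho'\in\{0,\rho\}$. Thus $B_2$ has at most one nonzero eigenvalue on $\mathbf 1^\perp$.

*Step 3: the graph of hexes.* Call two distinct hexes adjacent if they meet, and let $A$ be the adjacency matrix. By Step 1, this graph has order and valency
$$v=\langle4\rangle\frac{v_4}{v_3}=\langle4\rangle(q^7+1),\qquad \kappa=q^2\langle3\rangle\frac{v_3}{v_2}=q^2\langle3\rangle(q^5+1).$$
The vertex–hex incidence matrix $N$ has constant row and column sums, and
$$NN^{\mathsf T}=\frac{q^8B_2-J}{q^2-1},\qquad N^{\mathsf T}N=v_2\big(A+(q^5+1)I\big).$$
By Step 2, $A+(q^5+1)I$ has only one nonzero eigenvalue on $\mathbf 1^\perp$. It is determined by $\operatorname{tr}A=0$ and $\operatorname{tr}A^2=v\kappa$.

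The collinearity graph of the polar space $\mathsf H(7,q^2)$ has the same $v$ and $\kappa$, and its other eigenvalues are $q^6-1$ and $-(q^5+1)$. So the graph of hexes is strongly regular with the same parameters. In particular, two adjacent hexes have
$$\lambda=q^2-1+q^4(q^2+1)(q^3+1)$$
common neighbours.

*Step 4: the polar space.* The *pencil* of a quad $F$ is the set of $q^2+1$ hexes containing it. The quad $F$ contains $(q^2+1)(q^3+1)$ lines, and each lies in $q^4$ hexes outside the pencil. All these hexes are distinct, and each is adjacent to the whole pencil.

Together with the pencil itself, they account for all $\lambda$ common neighbours of any two members of the pencil. Hence a hex outside the pencil is adjacent to none, one or all of its members. The number adjacent to none is
$$v-(\lambda+2)-(q^2+1)(\kappa-1-\lambda).$$
This is zero, because the same count applies to a line of $\mathsf H(7,q^2)$.

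So hexes and pencils satisfy the one-or-all axiom, and no hex is adjacent to all the others. By Buekenhout–Shult [BS], they form a nondegenerate polar space. The hexes through a vertex form a singular $\mathrm{PG}(3,q^2)$, so the rank is at least 4. By Tits [Ti], the polar space is classical over $\mathbb F_{q^2}$. The eigenvalue $q^6-1$ forces rank 4, and the number of points then forces it to be $\mathsf H(7,q^2)$.

*Step 5: the hemisystem.* Send each vertex or line of $\Gamma$ to the set of hexes containing it. By Step 1, this maps vertices injectively to generators and lines injectively to planes of the polar space. It preserves both incidence and non-incidence.

The number of lines of $\Gamma$ is $2v_4\langle4\rangle/(q+1)$, which is the number of planes of $\mathsf H(7,q^2)$. So every plane arises from a line of $\Gamma$. It therefore lies in exactly $v_1=(q+1)/2$ of the generators arising from vertices. These generators form a hemisystem. ∎

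By Theorem A and Proposition 5.1, **no graph has parameters (1) with $D\ge4$.** This includes $q=3$.

## 6. Proof of Theorem B

Put $q=-b$, which is an integer at least 2 [BCN, Proposition 6.2.1]. The classical parameters give
$$a_i=[i]\big(a_1-\alpha(b+1)[i-1]\big),$$
$$a_2=(q-1)(c_2+q-1-a_1),\qquad b_1-b_2=q(c_2+q-2-a_1).$$

Suppose first that $b_1=b_2$. Then $a_1=c_2+q-2$ and $a_2=q-1$. There is no induced $K_{1,1,2}$ by (F1), so $a_2\ge c_2a_1$. This forces $c_2=1$ and $a_1=q-1$, and hence $a_i=a_1c_i$ for all $i$. By [BCN, Theorem 6.4.1], $\Gamma$ is the collinearity graph of a thick regular near $2D$-gon. It is $Q$-polynomial and has $c_2=1$, contrary to (F5).

So $b_1>b_2$, and therefore $a_2>0$. By (F1), (F2) and (F4), $\Gamma$ is $D$-bounded and $\beta=\alpha(1+b^D)/(1-b)$. Substituting into $a_1=\beta-1+\alpha([D]-1)$ gives
$$\alpha=-\frac{(a_1+1)(q+1)}{q-1},\qquad c_2=2+(q+1)a_1>1.$$
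If $a_1\ne0$, Weng's theorem applies. We have excluded its third case, so the result follows.

It remains to treat $a_1=0$. The possible parameters are known from work of Pan, Lu and Weng and of Hiraki (see [DKT, §5.2]), but a direct argument is short. A 4-flat has $b_i=q^{2i}\langle4-i\rangle$ and
$$c_2=2,\qquad c_3=(q^2-q+1)(q+2),\qquad c_4=(q^2+1)R,\qquad\text{where }R=q^3-q+2.$$
Its fourth valency is the integer
$$k_4=\frac{q^{12}(q^2+1)(q^4+1)(q^2+q+1)}{2(q+2)R}.$$

No odd prime dividing $R$ divides $q$ or $q-1$. We also have
$$R\equiv2(1-q)\pmod{q^2+1},\qquad q^4+1\equiv(q-1)^2\pmod R,$$
so no such prime divides $q^2+1$ or $q^4+1$. Finally, $R\equiv3-q\pmod{q^2+q+1}$, so $\gcd(R,q^2+q+1)$ divides 13. Therefore the odd part of $R$ divides 13.

If $q\not\equiv2\pmod4$, then $R\equiv2\pmod4$. So $R\le26$ and $q=3$. These are the parameters (1), which we have excluded.

If $q\equiv2\pmod4$, integrality of $k_4$ gives $R\mid13\cdot2^9$, so $q\le18$. The values $q=6,10,14,18$ give $R=212,992,2732,5816$, none of which divides $13\cdot2^9$. Hence $q=2$, $\alpha=-3$ and $\beta=-1-(-2)^D$. By (F6), $\Gamma$ is the Hermitian forms graph over $\mathbb F_4$. ∎
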